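# Unirational varieties with infinite unramified cohomology, and infinite torsion in Chow groups over $\overline{\mathbb Q}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a smooth projective unirational fivefold $Y$ over $\overline{\mathbb Q}$ with $H^4_{\rm nr}(Y,\mathbb Z/2)$ infinite. This disproves a conjecture of Bogomolov and Tschinkel. For every $n\ge2$ we also construct a fourfold over $\overline{\mathbb Q}$ whose Chow and Griffiths groups of one-cycles have infinite $n$-torsion.

## 1. Introduction

Throughout, $k=\overline{\mathbb Q}$, $n\ge 2$ and $\Lambda=\mathbb Z/n$. Call a $\Lambda$-module $A$ **large** if it contains a direct sum of infinitely many copies of $\Lambda$. Equivalently, $(n/\ell)A$ is infinite for every prime $\ell\mid n$.

### Previous results

Bogomolov and Tschinkel conjectured that a unirational variety over an algebraically closed field of characteristic zero has finite unramified cohomology [BT, Conjecture 3]. This is known in degrees at most 3; see [BT, §1]. Nonzero classes were found by Artin–Mumford [AM] in degree 2 and by Colliot-Thélène–Ojanguren [CTO] in degree 3. Schreieder [Sr1] found them on unirational $N$-folds in every degree $2\le i\le N-1$. These constructions exhibit only finitely many classes. On the side of cycles, Lange [La] recently found a rationally connected fivefold, a Mori fibre space over $\mathbb P^4$, with $\mathrm{Griff}^3/2\ne0$.

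For a smooth projective $N$-fold over an algebraically closed field of characteristic zero, $\mathrm{CH}^i[n]$ is finite if $i\le 2$ (Merkurjev–Suslin) or $i=N$ (Roitman). In the remaining codimensions the following was known.

* Over $\mathbb C$, the group $\mathrm{CH}^i[n]$ can be infinite for $3\le i\le N-1$, by Schoen [Sn1], Rosenschon–Srinivas [RS] and Totaro [To]. Their torsion cycles are algebraically trivial.
* There are complex fivefolds with $\mathrm{Griff}^3[n]$ infinite, by Schreieder [Sr2] for $n=2$ and Alexandrou [Al] for all $n$.
* All these examples use a transcendental parameter. Scavia [Sca] obtained examples over $\overline{\mathbb Q(t)}$ for primes $n>5$.
* Over $\overline{\mathbb Q}$, the cube of the Fermat cubic curve has $\mathrm{CH}^2/\ell$ infinite for all primes $\ell>5$, by Schoen [Sn2] and Scavia [Sca].

To my knowledge, infinite $n$-torsion was not known in any Chow group of a smooth projective variety over $\overline{\mathbb Q}$, nor in the Griffiths group of any complex fourfold.

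### New results

**Theorem A.** *For all $n\ge2$ and $i\ge4$ there is a smooth projective unirational variety $Y$ over $\overline{\mathbb Q}$, of dimension $i+n-1$, such that $H^i_{\rm nr}(Y,\mathbb Z/n)$ is large. If $n=2$, then $Y$ is birational to a conic bundle over $\mathbb P^i$. If $i=4$, then $\mathrm{Griff}^3[n]$ is large on every smooth projective model of $Y$.*

**Theorem B.** *For every $n\ge2$ there is a smooth projective fourfold $Z$ over $\overline{\mathbb Q}$ such that $\mathrm{Griff}^3(Z)[n]$ and $\mathrm{CH}^3(Z)[n]$ are large.*

**Theorem C.** *For every $n\ge 2$ there is a smooth projective threefold $X$ over $\overline{\mathbb Q}$ such that $\mathrm{CH}^2(X)/n$ is large.*

These groups inject under extension of algebraically closed fields, so the statements also hold over $\mathbb C$. By the norm residue theorem, $H^i_{\rm nr}(Y,\mathbb Z/n)$ injects into $H^i_{\rm nr}(Y,\mathbb Q/\mathbb Z(i-1))$. Thus the Bogomolov–Tschinkel conjecture fails with either choice of coefficients.

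Degree 4 in Theorem A is the least possible. Hu–Wu [HW] and Tian–Xu [TX] show in recent preprints that $\mathrm{Griff}_1=0$ for rationally connected complex varieties. Together with Lemma 5.1 below, this implies that dimension 5 is also the least possible. Our proofs do not use their result.

Dimension 4 in Theorem B is the least possible. The products $Z\times\mathbb P^{N-4}$ have large $\mathrm{Griff}^i[n]$ in the entire possible range $3\le i\le N-1$.

Theorem C covers the missing primes $2,3,5$. The product of the threefold for $n=30$ with Scavia's threefold is a variety over $\overline{\mathbb Q}$ with $\mathrm{CH}^2/\ell$ infinite for every prime $\ell$.

### Method

Kok and Zhou [KZ], following Rost [Ros], transport an unramified class $\alpha$ without a moving lemma by multiplying it by a parameter $t$ and taking a residue. Combined with pushforward, this gives an action of correspondences, which they use to control torsion cycles.

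Our construction resembles this mechanism, but keeps the intermediate class $(t)\cup\alpha$. We push it forward to a rational variety, where its residue along a divisor is $\alpha$. We then pass to a fibration that kills the residue but not the class. The operation commutes with an open subgroup of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, and this reduces the survival of infinitely many classes to the survival of a single one.

Several ideas are borrowed. Killing residues by a fibration comes from [AM, CTO]. Proving nonvanishing by degenerating until a rational point appears comes from [Sr1]. Detecting symbols on Tate curves is due to Gabber [Ga]. The Galois argument and the use of complex multiplication fibres adapt ideas of Bloch–Esnault [BE] and Schoen [Sn2]. The link between degree 4 classes and torsion cycles is due to Voisin [Vo].

## 2. Preliminaries

### Galois cohomology

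Fix an isomorphism $\mu_n\cong\Lambda$. For a field $F\supset k$ write $H^i(F)=H^i(F,\Lambda)$. Let $(x)\in H^1(F)=F^*/F^{*n}$ be the class of $x$, and let $(x_1,\dots,x_d)$ denote the cup product.

Every discrete valuation of $F$ is trivial on $k$, since $k^*$ is divisible. For $F/k$ finitely generated, $H^i_{\rm nr}(F)$ is the group of classes with zero residue at every discrete valuation. It equals $H^i_{\rm nr}(Y,\Lambda)=H^0(Y,\mathcal H^i(\Lambda))$ for any smooth projective model $Y$.

We use the following standard facts [CT, Ros].

* If $F$ is complete for a normalized discrete valuation $w$ with residue field $\kappa$, there is an exact sequence
$$0\to H^i(\kappa)\to H^i(F)\xrightarrow{\partial}H^{i-1}(\kappa)\to0,$$
and $\partial((g)\cup\beta)=w(g)\beta$ for $\beta\in H^{i-1}(\kappa)$.
* Corestriction along finite étale algebras commutes with base change and with residues. Restrictions, corestrictions and products of unramified classes are unramified.
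* A field of transcendence degree $d$ over $k$ has cohomological dimension at most $d$. A purely transcendental extension of $k$ has $H^i_{\rm nr}=0$ for $i>0$.

**Lemma 2.1.**

(a) *Let $L/k$ be finitely generated of transcendence degree $d$, and let $\alpha\in H^d_{\rm nr}(L)$. Then $\alpha$ vanishes in every complete discretely valued field $F\supset L$ whose valuation is nontrivial on $L$.*

(b) *If $V$ is a smooth geometrically integral variety over a field $F\supset k$ and $V(F)\neq\emptyset$, then $H^i(F)\to H^i(F(V))$ is injective.*

*Proof.* (a) The field $F$ contains the completion of $L$ at a discrete valuation. In that completion, $\alpha$ comes from $H^d$ of the residue field. This group is zero, because the residue field has transcendence degree less than $d$.

(b) Completing at a rational point embeds $F(V)$ in $F((t_1))\cdots((t_m))$. At each step, $\beta\mapsto\partial((t_j)\cup\beta)$ is a left inverse to restriction. ∎

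### A test field

Fix a prime $p\nmid 6n$ and a $p$-adic valuation $v$ of $k$ with $v(p)=1$. Choose real numbers $r_1,r_2,\dots$ such that $1,r_1,r_2,\dots$ are linearly independent over $\mathbb Q$. Extend $v$ to $k(T_1,T_2,\dots)$ by
$$v\Big(\sum c_IT^I\Big)=\min_I\,\big(v(c_I)+I\cdot r\big).$$
Let $\Omega$ be the completion. Its residue field is $\overline{\mathbb F}_p$ and its value group is $\Gamma=\mathbb Q\oplus\bigoplus_i\mathbb Zr_i$.

By Hensel's lemma, $v$ induces an isomorphism $\Omega^*/\Omega^{*n}\cong\Gamma/n\Gamma$. In particular, every element of rational valuation is an $n$-th power.

**Lemma 2.2.** *If $x_1,\dots,x_d\in\Omega^*$ satisfy $(x_i)=(T_i)$, then $(x_1,\dots,x_d)$ has order $n$ in $H^d(\Omega)$. Hence this class does not come from any subfield of transcendence degree less than $d$ over $k$. In particular, the $x_i$ are algebraically independent over $k$.*

*Proof.* The maximal tame extension of $\Omega$ is generated by the roots $T_i^{1/m}$ with $p\nmid m$. Its Galois group is a product of copies of $\prod_{\ell\ne p}\mathbb Z_\ell$, one for each $T_i$. Wild inertia is pro-$p$, so this product computes $H^*(\Omega)$. The classes $(T_i)$ are its coordinate characters. On the product of the first $d$ copies, their cup product generates $H^d\cong\Lambda$. The remaining assertions follow from the bound on cohomological dimension. ∎

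### An auxiliary curve

Put
$$h(z)=\frac{z(1-z)}{z-p},$$
and let $C$ be the smooth projective curve with function field $k(z,h(z)^{1/n})$. The cyclic cover $C\to\mathbb P^1$ is totally ramified over $0,1,p,\infty$ and étale elsewhere. Hence $\operatorname{div}_C(z)$ is divisible by $n$, and $(z)$ is unramified.

For each $i\ge3$ choose $z_i\in k^*T_i$ with $0<v(z_i)<1$. Then $v(h(z_i))=0$, so $h(z_i)$ is an $n$-th power. We obtain a point $\gamma_i\in C(\Omega)$ with coordinate $z_i$, and $(z_i)=(T_i)$.

## 3. A Galois orbit of unramified symbols

**Proposition 3.1.** *For every $d\ge3$ there exist a finitely generated extension $L\subset\Omega$ of $k$ of transcendence degree $d$, elements $x_1,\dots,x_d\in L^*$, a subgroup $U\subset H^d_{\rm nr}(L)$, and a model of $L$ over a number field $k_0$, with the following properties.*

1. *$(x_i)=(T_i)$ in $H^1(\Omega)$ for $1\le i\le d$.*
2. *$U\subset (x_1)\cup H^{d-1}(L)$.*
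3. *For every number field $k_1\supset k_0$ there are $\sigma\in\mathrm{Gal}(k/k_1)$ and $\alpha\in U$ such that*
$$\sigma\alpha-\alpha=\alpha_0:=(x_1,\dots,x_d).$$

*Proof.* Steps 1–5 treat $d=3$.

**Step 1: the field $L$.** Embed $k(C)$ in $\Omega$ by $\gamma_3$, and put $j=1/(p(1+z))$. Then $k(j)=k(z)$ and $v(j)=-1$. The extension $k(C)/k(j)$ is unramified over $j=\infty$, which is the point $z=-1$.

Consider the elliptic curve
$$E:\quad y^2+xy=x^3-\frac{36}{j-1728}\,x-\frac1{j-1728}.$$
It has invariant $j$, discriminant $j^2/(j-1728)^3$, and $-c_4/c_6=1$. Over any complete real-valued extension in which $j$ has negative valuation, it is therefore a Tate curve [Ta].

In particular $E(\Omega)=\Omega^*/q^{\mathbb Z}$ with $v(q)=1$, compatibly with finite Galois extensions of $\Omega$. Since $q$ is an $n$-th power, the group
$$E[n]=\mu_n\times\langle q^{1/n}\rangle\cong\Lambda^2$$
is rational over $\Omega$. Let $\varphi,\psi:E[n]\to\Lambda$ be the first and second projections.

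Let $B$ be the smooth projective curve with function field $k(C)(E[n])\subset\Omega$. Let $B^\circ\subset B$ be the open set where $j\ne0,1728,\infty$ and $j:B\to\mathbb P^1$ is étale. The equation above defines an elliptic scheme $\mathcal E\to B^\circ$ with constant $n$-torsion. Set
$$X^\circ=\mathcal E\times_{B^\circ}\mathcal E,\qquad L=k(X^\circ).$$

Multiplication by $n$ on $\mathcal E$ is an $E[n]$-torsor. Its pushouts by $\varphi$ and $\psi$ are classes $a,c\in H^1(\mathcal E,\Lambda)$. At a point $u\in\Omega^*/q^{\mathbb Z}$, the torsor has cocycle $g\mapsto g(u^{1/n})/u^{1/n}\in\mu_n$. Hence
$$a(u)=(u),\qquad c(u)=0.$$

Write $a_i=\mathrm{pr}_i^*a$. At the point $(T_1,T_2)\in X^\circ(\Omega)$, the class $a_1\cup a_2\cup(z)$ has value $(T_1,T_2,T_3)$. By Lemma 2.2 this point lies over the generic point of $X^\circ$, so it embeds $L$ in $\Omega$.

Choose $x_0,x_1,x_2\in L^*$ representing $\mathrm{pr}_1^*c,\ a_1,\ a_2$ respectively, and put $x_3=z$. Property (1) holds. For use in §6, note that
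$$x_0\in\Omega^{*n}.\tag{3.1}$$

**Step 2: the group $U$.** Call $b\in B^\circ(k)$ *special* if the restriction of $a_1\cup a_2$ to $\mathcal E_b\times\mathcal E_b$ is the first Chern class of a line bundle. Define
$$U=\{(x_1,x_2,f):\ f\in k(B)^*,\ n\mid\operatorname{ord}_b f\text{ for every non-special }b\in B(k)\}.$$
This is a group satisfying (2). We check that its elements are unramified. Let $w$ be a discrete valuation of $L$.

If $w$ is centred at a non-special closed point $b$ of $B$, then $f$ is an $n$-th power in the completion of $k(B)$ at $b$. The symbol therefore vanishes in the completion of $L$.

Otherwise $w$ has a centre on $X^\circ$, because $X^\circ\to B^\circ$ is proper. The residue is $w(f)$ times the pullback of $a_1\cup a_2$ to the residue field. If $w$ is trivial on $k(B)$, then $w(f)=0$. If $w$ lies over a special point, the pullback is the Chern class of a line bundle over a field, hence zero.

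We will use the following criterion. Let $M\in\operatorname{End}(E[n])$ be defined by $\varphi M=0$ and $\psi M=\varphi$. It has trace zero.

> $(\ast)$ If $\mathcal E_b$ has an endomorphism $\nu$ acting as $M$ on $E[n]$, then $b$ is special.

Indeed, $a,c$ form a basis of $H^1(\mathcal E_b,\Lambda)=\operatorname{Hom}(E[n],\Lambda)$. The divisor $\Delta-\mathcal E_b\times0-0\times\mathcal E_b$ represents the middle Künneth component of the diagonal. Its class is thus a unit multiple of
$$\mathrm{pr}_1^*a\cup\mathrm{pr}_2^*c-\mathrm{pr}_1^*c\cup\mathrm{pr}_2^*a.$$
Since $\nu^*c=a$ and $\nu^*a=0$, its pullback by $1\times\nu$ is a unit multiple of $a_1\cup a_2$. This proves $(\ast)$.

**Step 3: monodromy.** Let $J$ be the Jacobian of $B$ and let $\iota:B\to J$ be an Abel–Jacobi map. Choose a number field $k_0\supset\mu_{n^2}$ over which $B,\mathcal E,\iota$, the $x_i$, all sections of $\mathcal E[n]$ and all points of $J[n]$ are defined. Fix a number field $k_1\supset k_0$.

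An element $g\in\pi_1(B^\circ_{k_1})$ acts on $E[n^2]$ by
$$y\mapsto y+\rho(g)(ny),\qquad \rho(g)\in\operatorname{End}(E[n]).$$
The map $\rho$ is a homomorphism. By the Weil pairing, it takes values in the additive group $\mathfrak{sl}_2(\Lambda)$ of trace-zero endomorphisms. Pulling back $[n]:J\to J$ along $\iota$ gives a second homomorphism $\tau:\pi_1(B^\circ_{k_1})\to J[n]$.

We claim that the map on the geometric fundamental group
$$(\rho,\tau):\pi_1(B^\circ_k)\longrightarrow G:=\mathfrak{sl}_2(\Lambda)\times J[n]\tag{3.2}$$
is surjective. The map $\tau$ is surjective because $H^1(J,\Lambda)\cong H^1(B,\Lambda)$. It kills all inertia groups, because its cover is étale over $B$. It suffices to show that the images of the inertia groups under $\rho$ generate $\mathfrak{sl}_2(\Lambda)$.

Classically, $\mathrm{Gal}(k(j)(E[n^2])/k(j))=\mathrm{SL}_2(\mathbb Z/n^2)$; see [Roh, §1]. Over $k((1/j))$, the Tate parameter is a uniformizer. Hence, in a suitable basis, the inertia groups over $j=\infty$ act through the conjugates of the upper unipotent subgroup, and every conjugate occurs.

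These inertia groups fix $k(C)$. Their subgroups acting trivially on $E[n]$ are therefore inertia groups of $B$. So the images under $\rho$ of the inertia groups of $B$ contain all $\mathrm{SL}_2(\Lambda)$-conjugates of the first of the matrices
$$\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad\begin{pmatrix}0&0\\-1&0\end{pmatrix},\qquad\begin{pmatrix}-1&1\\-1&1\end{pmatrix}.$$
All three matrices are such conjugates, and they span $\mathfrak{sl}_2(\Lambda)$. This proves the claim.

**Step 4: special points with prescribed Frobenius.** Write $\operatorname{div}_B(z)=nD_z$ and put $\delta=[D_z]\in J[n]$.

Spread out $B^\circ,\mathcal E,J,\iota$ and the $G$-cover defined by $(\rho,\tau)$ over a ring of $S$-integers of $k_1$. After enlarging $S$, we may assume that:

* $6n\,j(j-1728)$ is invertible, and $j$ is étale;
* $\mathcal E$ and $J$ are abelian schemes with constant $n$-torsion;
* the $G$-cover is finite étale, and its total space has geometrically connected fibres over the ring of $S$-integers.

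The last condition can be arranged by (3.2). Fix a prime $\mathfrak m\notin S$.

We apply the Chebotarev theorem for curves over finite fields. Over an extension $\mathbb F$ of the residue field of $\mathfrak m$, each element of $G$ is the Frobenius of $|\mathbb F|/|G|+O(|\mathbb F|^{1/2})$ points of $B^\circ(\mathbb F)$. Only finitely many geometric points have supersingular fibre. So for large $\mathbb F$ there are points $\bar b_0,\bar b_1\in B^\circ(\mathbb F)$ with ordinary fibres and with arithmetic Frobenius elements
$$(M,0)\qquad\text{and}\qquad(M,\delta).$$

Let $R$ be the ring of integers of the unramified extension of $(k_1)_{\mathfrak m}$ with residue field $\mathbb F$. An ordinary elliptic curve over $\mathbb F$ has a canonical lift to $R$, to which all its endomorphisms lift (Deuring, Serre–Tate; see [Me, Ch. V, §3]). The lift has complex multiplication, so its $j$-invariant is algebraic.

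Since $j$ is étale, $\bar b_i$ lifts to a point $b_i\in B^\circ(R)$ whose $j$-invariant is that of the canonical lift of $\mathcal E_{\bar b_i}$. The scheme of isomorphisms between $\mathcal E_{b_i}$ and this canonical lift is finite étale over $R$, because $6j(j-1728)$ is invertible. It has an $\mathbb F$-point, so the two lifts are isomorphic.

Embed $k$ over $k_1$ in an algebraic closure of $\operatorname{Frac}R$. Let $\sigma\in\mathrm{Gal}(k/k_1)$ be the restriction of an arithmetic Frobenius automorphism over $\operatorname{Frac}R$. Since $j(b_i)$ is algebraic, $b_i$ is a point of $B^\circ(k)$, and it is fixed by $\sigma$.

The Frobenius endomorphism $\pi$ of $\mathcal E_{\bar b_i}$ acts on the $n^2$-torsion by $y\mapsto y+M(ny)$. Thus $\pi-1$ kills the $n$-torsion, and $\pi-1=n\nu$ for an endomorphism $\nu$ acting as $M$ on the $n$-torsion. This endomorphism lifts to $\mathcal E_{b_i}$, and is defined over $k$. By $(\ast)$, both $b_0$ and $b_1$ are special.

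Choose $y_i\in J(k)$ with $ny_i=\iota(b_i)$. The scheme $[n]^{-1}(\iota(b_i))$ is finite étale over $R$, so our choice of Frobenius elements gives
$$\sigma y_0=y_0,\qquad\sigma y_1=y_1+\delta.$$

**Step 5: property (3).** Let $D$ be a divisor of class $y_1-y_0$. There is $f\in k(B)^*$ with
$$\operatorname{div}f=nD-b_1+b_0.$$
Then $\alpha=(x_1,x_2,f)$ belongs to $U$.

We have $\operatorname{div}(\sigma f/f)=n(\sigma D-D)$, and $\sigma D-D$ has class $\delta=[D_z]$. Therefore $\sigma f/f\in z\cdot k(B)^{*n}$. As $\sigma$ fixes $x_1$, $x_2$ and $\mu_n$, we get
$$\sigma\alpha-\alpha=(x_1,x_2,z)=\alpha_0.$$

**Step 6: $d>3$.** Use the function field of $X^\circ\times C^{d-3}$, and let $x_4,\dots,x_d$ be the coordinates $z$ on the new factors. The points $\gamma_4,\dots,\gamma_d$ extend our $\Omega$-point of $X^\circ$ to this product, and the resulting point is generic by Lemma 2.2. Multiply the group $U$ of Step 2 by the unramified, Galois-invariant class $(x_4,\dots,x_d)$. Properties (1)–(3) follow. ∎

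The next lemma reduces infinitude to one nonvanishing statement.

**Lemma 3.2.** *Take $L,U,\alpha_0$ as in Proposition 3.1. Let $F/k$ be finitely generated, with a model over a number field. Let $\Phi:H^d(L)\to H^i(F)$ be a homomorphism that commutes with an open subgroup of $\mathrm{Gal}(k/k_0)$. If $\Phi(\alpha_0)$ has order $n$, then $\Phi(U)$ is large.*

*Proof.* Fix a prime $\ell\mid n$, put $\Psi=(n/\ell)\Phi$, and suppose that $\Psi(U)$ is finite. Galois cohomology commutes with direct limits of fields, so every element of $H^i(F)$ has open stabilizer. Hence there is a number field $k_1\supset k_0$ such that $\mathrm{Gal}(k/k_1)$ commutes with $\Psi$ and fixes $\Psi(U)$ pointwise. With $\sigma,\alpha$ as in property (3),
$$\Psi(\alpha_0)=\sigma\Psi(\alpha)-\Psi(\alpha)=0.$$
This contradicts the assumption on the order of $\Phi(\alpha_0)$. ∎

**Proof of Theorem C.** Take $d=3$ and $\Phi=\mathrm{id}$. By Lemmas 2.2 and 3.2, $H^3_{\rm nr}(L)$ is large. For a smooth projective model $X$ of $L$, Bloch–Ogus theory [BO] gives an exact sequence
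$$H^3(X,\Lambda)\to H^3_{\rm nr}(X,\Lambda)\to\mathrm{CH}^2(X)/n.$$
Its first term is finite, so its last term is large. ∎

## 4. The unirational varieties

Let $d=i-1$, and take the data of Proposition 3.1. The field $K=k(x_1,\dots,x_d)$ is purely transcendental by Lemma 2.2, and $L/K$ is finite. Write $L=K(\theta)$, and let $P\in K[t]$ be the monic minimal polynomial of $\theta$. Put $K'=K(x_1^{1/n})$.

For $s\in k^*$, let $V$ be the variety over $K(t)$ defined by
$$N_{K'/K}(u)=1+\frac{s}{P(t)}.\tag{4.1}$$
It is a torsor under the norm-one torus. Hence it is smooth and geometrically integral of dimension $n-1$. Let $F$ be its function field, and let $Y$ be a smooth projective model of $F$ over $k$. Then $\dim Y=d+n=i+n-1$.

Over the purely transcendental field $K'(t)=k(x_1^{1/n},x_2,\dots,x_d,t)$, equation (4.1) becomes $u_1\cdots u_n=1+s/P(t)$, which defines a rational variety. Thus $Y$ is unirational. For $n=2$, equation (4.1) is the conic bundle
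$$u_0^2-x_1u_1^2=1+s/P(t).$$

For $\alpha\in H^d(L)$ define
$$\Theta(\alpha)=\operatorname{cores}_{L(t)/K(t)}\big((t-\theta)\cup\alpha\big)\in H^{d+1}(K(t)).$$
Let $\Phi(\alpha)$ be its restriction to $F$.

**Lemma 4.1.** *For every $s\in k^*$, we have $\Phi(U)\subset H^{d+1}_{\rm nr}(F)$.*

*Proof.* Let $\alpha\in U$. Let $w$ be a normalized discrete valuation of $F$, with completion $F_w$ and residue field $\kappa$. Write $L\otimes_KF_w=\prod_jF_j$, a product of complete fields with valuations $w_j$. In $H^{d+1}(F_w)$,
$$\Phi(\alpha)=\sum_j\operatorname{cores}_{F_j/F_w}\big((t-\theta)\cup\alpha\big).$$
If $w$ is nontrivial on $K$, every summand vanishes by Lemma 2.1(a).

Suppose that $w$ is trivial on $K$. Then each $w_j$ is trivial on $L$. The extensions $F_j/F_w$ are unramified, and their residue fields satisfy $\prod_j\kappa_j=L\otimes_K\kappa$. Therefore
$$\partial_w\Phi(\alpha)=\sum_jw_j(t-\theta)\,\operatorname{cores}_{\kappa_j/\kappa}(\alpha_{\kappa_j}).\tag{4.2}$$
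Since $P(t)$ is the norm of $t-\theta$, we also have
$$w(P(t))=\sum_j[\kappa_j:\kappa]\,w_j(t-\theta).\tag{4.3}$$

*Case 1: $w(t)<0$.* All $w_j(t-\theta)$ equal $w(t)$. So (4.2) is $w(t)$ times the restriction of $\operatorname{cores}_{L/K}\alpha$. The latter class lies in $H^d_{\rm nr}(K)=0$.

*Case 2: $w(t)\ge0$ and $w(P(t))=0$.* All $w_j(t-\theta)$ are nonnegative, so they vanish by (4.3).

*Case 3: $w(t)\ge0$ and $m=w(P(t))>0$.* The residue $\bar t\in\kappa$ is a simple root of $P$. It defines a $K$-embedding $L\to\kappa$, which corresponds to the unique factor in which $t-\theta$ is not a unit. That factor has residue field $\kappa$. By (4.2) and (4.3),
$$\partial_w\Phi(\alpha)=m\,\alpha_\kappa.$$

Let $e$ be the order of $(x_1)$ in $H^1(\kappa)$. By Kummer theory, $K'\otimes_KF_w$ is a product of unramified extensions of degree $e$. Every nonzero norm from this algebra has valuation divisible by $e$. The right side of (4.1) has valuation $-m$, so $e\mid m$. By property (2), $e\,\alpha_\kappa=0$. The residue therefore vanishes. ∎

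**Lemma 4.2.** *If $s$ is a sufficiently high power of $p$, then $\Phi(\alpha_0)$ has order $n$.*

*Proof.* Recall that $K\subset L\subset\Omega$. Choose $\varepsilon\in k^*T_{d+1}$, with $v(\varepsilon)$ large as specified below. By Lemma 2.2, $\varepsilon$ is transcendental over $L$. Thus $t\mapsto\theta+\varepsilon$ embeds $K(t)$ in $\Omega$.

Write $P(S)=(S-\theta)P_1(S)$ in $L[S]$. Let $A=L[S]/(P_1)$, and let $\theta'\in A$ be the class of $S$. Then $A$ is an étale $L$-algebra, $\theta-\theta'$ is a unit of $A$, and
$$L\otimes_K\Omega=\Omega\times A_\Omega,\qquad A_\Omega=A\otimes_L\Omega.$$
Let $\alpha_0'\in H^d(A)$ be the image of $\alpha_0$ under the $K$-homomorphism $\theta\mapsto\theta'$. Base change gives
$$\Theta(\alpha_0)_\Omega=(\varepsilon)\cup\alpha_0+\operatorname{cores}_{A_\Omega/\Omega}\big((\theta-\theta'+\varepsilon)\cup\alpha_0'\big).$$

For $v(\varepsilon)$ large, $1+\varepsilon/(\theta-\theta')$ is an $n$-th power in each factor of $A_\Omega$, by Hensel's lemma. The second summand is then the restriction of
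$$\operatorname{cores}_{A/L}\big((\theta-\theta')\cup\alpha_0'\big)\in H^{d+1}(L)=0.$$
Consequently $\Theta(\alpha_0)_\Omega=(T_{d+1},T_1,\dots,T_d)$, which has order $n$.

Now take $s=p^N$ with $N>v(P(\theta+\varepsilon))$. The right side of (4.1) is a unit of $\Omega$, so it equals $\eta^n$ for some $\eta\in\Omega$. The scalar $u=\eta$ is an $\Omega$-point of $V$. By Lemma 2.1(b), $\Theta(\alpha_0)$ still has order $n$ over $\Omega(V)$. This field contains $F$, which proves the lemma. ∎

Fix such an $s$. The construction involves finitely many elements, so it is defined over a number field. Thus $\Phi$ commutes with an open Galois subgroup. By Lemmas 3.2, 4.1 and 4.2, $\Phi(U)$ is a large subgroup of $H^i_{\rm nr}(Y,\Lambda)$. This proves Theorem A, except for its last sentence.

## 5. From unramified classes to torsion cycles

The following is a weak form of Voisin's comparison [Vo]; compare [KZ, §4.2].

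**Lemma 5.1.** *Let $Y$ be a smooth projective complex variety such that $\mathrm{CH}_0(Y)\otimes\mathbb Q$ is supported on a closed subset of dimension at most 3. There is a homomorphism*
$$H^4_{\rm nr}(Y,\Lambda)\to\mathrm{Griff}^3(Y)[n]$$
*with finite kernel.*

*Proof.* Consider the Bloch–Ogus spectral sequence
$$E_2^{a,b}=H^a(Y,\mathcal H^b(\mathbb Z))\Longrightarrow H^{a+b}(Y(\mathbb C),\mathbb Z).$$
By [BO], $E_2^{a,b}=0$ for $a>b$. Moreover $E_2^{3,3}=\mathrm{CH}^3(Y)/\mathrm{alg}$, and the edge map on this group is the cycle class map.

By [CTV, Théorème 3.1], the sheaves $\mathcal H^b(\mathbb Z)$ are torsion-free, and
$$0\to\mathcal H^4(\mathbb Z)\xrightarrow{n}\mathcal H^4(\mathbb Z)\to\mathcal H^4(\Lambda)\to0$$
is exact. Under our hypothesis, the Bloch–Srinivas decomposition of the diagonal [BS] shows that $H^0(Y,\mathcal H^4(\mathbb Z))$ is killed by a positive integer; see [CTV, Proposition 3.3] and its proof. This group is therefore zero, and $H^4_{\rm nr}(Y,\Lambda)$ injects into $E_2^{1,4}$.

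The differential $d_2:E_2^{1,4}\to E_2^{3,3}$ has image in $\mathrm{Griff}^3(Y)$. No differential enters $E^{1,4}$, and all later outgoing differentials have zero target. Hence $\ker d_2=E_\infty^{1,4}$. This is a subquotient of $H^5(Y(\mathbb C),\mathbb Z)$, so its $n$-torsion is finite. ∎

**Corollary 5.2.** *Let $Y$ be smooth and projective over $k$, and suppose that $Y_{\mathbb C}$ satisfies the hypothesis of Lemma 5.1. If $H^4_{\rm nr}(Y,\Lambda)$ is large, so are $\mathrm{Griff}^3(Y)[n]$ and $\mathrm{CH}^3(Y)[n]$.*

*Proof.* Under extension of algebraically closed fields, unramified cohomology injects and cycle groups modulo algebraic equivalence are unchanged. Lemma 5.1 thus gives the first assertion. Algebraically trivial cycles over $k$ form a divisible group. Hence $\mathrm{CH}^3(Y)[n]\to(\mathrm{CH}^3(Y)/\mathrm{alg})[n]$ is surjective, which gives the second. ∎

A smooth projective unirational complex variety has $\mathrm{CH}_0=\mathbb Z$. Since unramified cohomology is a birational invariant, Corollary 5.2 completes the proof of Theorem A. ∎

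## 6. The fourfold: proof of Theorem B

Take $d=3$, and keep the notation of §3. Let $t$ be a new variable and set
$$F=L(t)(\eta),\qquad\eta^n=x_0\,h(t).$$
This extension of $L(t)$ has degree $n$, since $h$ has a simple zero at $0$. Let $Z$ be a smooth projective model of $F$ over $k$. It has dimension 4. Define
$$\Phi:H^3(L)\to H^4(F),\qquad\Phi(\alpha)=(t)\cup\alpha.$$

**The classes $\Phi(U)$ are unramified.** Let $\alpha\in U$, and let $w$ be a normalized discrete valuation of $F$. If $w$ is nontrivial on $L$, then $\alpha$ vanishes in the completion, by Lemma 2.1(a). Otherwise the residue is $w(t)\,\alpha_{\kappa(w)}$. If $w(t)\ne0$, the formula for $h$ gives
$$w(t)=w(x_0h(t))=n\,w(\eta).$$
The residue is therefore zero.

**The group $\Phi(U)$ is large.** By Lemma 2.2, $t\mapsto z_4$ embeds $L(t)$ in $\Omega$. Both $x_0$ and $h(z_4)$ are $n$-th powers in $\Omega$, by (3.1) and the choice of $z_4$. So the embedding extends to $F$. It sends $\Phi(\alpha_0)$ to $(T_4,T_1,T_2,T_3)$, which has order $n$. As $\Phi$ is defined over $k_0$, Lemma 3.2 shows that $H^4_{\rm nr}(Z,\Lambda)$ is large.

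**Zero-cycles are supported on a threefold.** We now work over $\mathbb C$. The torsor $c$ is the isogeny $\mathcal E'=\mathcal E/\ker\psi\to\mathcal E$ induced by $[n]$. The group $\Lambda$ acts on it by translations by torsion sections. The variety $X'=\mathcal E'\times_{B^\circ}\mathcal E$ is obtained generically by adjoining $x_0^{1/n}$ to $L$.

Take a copy of $C$ with coordinate $t$. The formula $\eta=x_0^{1/n}h(t)^{1/n}$ defines a dominant rational map
$$g:X'\times C\dashrightarrow Z.$$
Identify $\Lambda$ with the deck group of $C\to\mathbb P^1$ in such a way that $g$ is invariant under the diagonal action.

Let $\overline{X'}$ be a smooth projective compactification of $X'$. The closure of the graph of $g$ induces
$$g_*:\mathrm{CH}_0(\overline{X'}\times C)\to\mathrm{CH}_0(Z),$$
and this map agrees with $g$ on points where $g$ is defined. Let $o\in C$ be the point over $t=0$. The map $g$ is defined at the generic point of the divisor $X'\times\{o\}$. Let $W\subset Z$ be the closure of the image of this divisor, so that $\dim W\le3$.

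For $x\in X'$ and $\lambda\in\Lambda$, the points $x$ and $\lambda x$ lie on a complete elliptic curve in $X'$ and differ by a torsion point. So $[\lambda x]=[x]$ in $\mathrm{CH}_0(\overline{X'})\otimes\mathbb Q$. For $\gamma\in C$, we have $\sum_\lambda[\lambda\gamma]=n[o]$ in $\mathrm{CH}_0(C)$, since both sides are fibres of $C\to\mathbb P^1$.

For general $(x,\gamma)$ we conclude that, in $\mathrm{CH}_0(Z)\otimes\mathbb Q$,
$$n[g(x,\gamma)]=g_*\sum_\lambda[(\lambda x,\lambda\gamma)]=g_*\sum_\lambda[(x,\lambda\gamma)]=n[g(x,o)].$$
The points $g(x,\gamma)$ cover a dense open subset of $Z$, and the points of any dense open subset generate $\mathrm{CH}_0(Z)$. Thus $\mathrm{CH}_0(Z_{\mathbb C})\otimes\mathbb Q$ is supported on $W$.

Corollary 5.2 now proves Theorem B. ∎
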